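\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of KPZ scaling for polymers with unbounded jumps]
{Failure of KPZ scaling for directed polymers in random environment with unbounded jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider a directed polymer in a Bernoulli environment whose reference walk makes a jump $x$ with probability proportional to $\exp\{-c|x|^\alpha\}$. The disorder is bounded and independent, and the jumps have moments of all orders. Nevertheless, the model is not in the KPZ universality class when $\alpha$ is small. Our main result is that the logarithm of the partition function stays within $n^{K/\log(1/\alpha)}$ of its linear approximation, in every dimension and at every temperature including zero. Thus the fluctuation exponent $\chi$ tends to zero with $\alpha$, even in dimension $1+1$. The same bound holds for the associated directed first passage percolation. We also prove that the wandering exponent $\xi$ satisfies $\chi\le\alpha\xi$ and, at positive temperature, $\xi\ge 1/(d+2\alpha)$. In dimension $1+1$, this excludes the KPZ values $(\chi,\xi)=(1/3,2/3)$ for all $\alpha<1/2$ and the relation $\chi=2\xi-1$ for all $\alpha<1/3$.
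\end{abstract}

\maketitle

\section{Introduction and main results}

A directed polymer in random environment is a random walk whose law is reweighted by space-time disorder. Let $((X_n)_{n\ge0},P)$ be a random walk on $\Z^d$ with $X_0=0$, and let $((\eta(j,x))_{(j,x)\in\N\times\Z^d},Q)$ be independent and identically distributed. We write $P[\cdot]$ and $Q[\cdot]$ for expectations and $|\cdot|$ for the $l^1$-norm. With $H_n^\eta=\sum_{j=1}^n\eta(j,X_j)$, the partition function and the polymer measure at inverse temperature $\beta$ are
\[
Z_n=P[e^{\beta H_n^\eta}],\qquad {\rm d}\mu_n=Z_n^{-1}e^{\beta H_n^\eta}\,{\rm d}P .
\]
The free energy $\varphi=\lim_n n^{-1}\log Z_n$ gives the leading order. What lies beyond it is measured by the fluctuation and wandering exponents
\begin{align*}
\chi&=\inf\{\zeta>0: n^{-\zeta}(\log Z_n-m_n)\to0\text{ for some real sequence }(m_n)\},\\
\xi&=\inf\{\zeta>0:\mu_n(\textstyle\max_{j\le n}|X_j|\le n^\zeta)\to1\},
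\end{align*}
where both limits are in $Q$-probability.

\subsection{KPZ scaling and unbounded jumps}
The Kardar--Parisi--Zhang (KPZ) theory predicts that $\chi=2\xi-1$, and that $\chi=1/3$ and $\xi=2/3$ when $d=1$ and $\beta\neq0$. These values are supposed to be insensitive to microscopic details as long as the disorder has light tails and short range correlations. In particular, one might expect the reference walk to matter only through its Brownian scaling limit.

We show that this is false for the model introduced by Comets, Fukushima, Nakajima and Yoshida~\cite{CFNY}, in which the jumps have a stretched exponential tail. Long jumps are invisible in the scaling limit of such a walk. The polymer, however, can pay for them with the energy that it gains from the disorder, and this drastically reduces the fluctuations of $\log Z_n$.

\subsection{Setting and Results}
From now on $\alpha\in(0,1)$, $c_2>0$ and
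\[
P(X_{n+1}=z\mid X_n=y)=f(|y-z|),\qquad f(k)=c_1\exp\{-c_2k^\alpha\},
\]
where $c_1$ is the normalizing constant. The environment is Bernoulli with $Q(\eta(1,0)=1)=p\in(0,1)$. We allow $\beta\in[-\infty,\infty)$, and read $e^{\beta\eta}$ as $1_{\{\eta=0\}}$ when $\beta=-\infty$. In all these cases $n^{-1}\log Z_n$ converges almost surely to a finite constant $\varphi$; see \cite[Section~1]{CFNY}.

We also consider the directed first passage percolation which describes the limit $p\uparrow1$ at $\beta=-\infty$ in~\cite{CFNY}. Let $\omega$ be a Poisson process on $\N\times\R^d$ with unit intensity on each section, and set
\[
T_n=\min\Big\{\sum_{j=1}^n|x_j-x_{j-1}|^\alpha: x_0=0,\ (j,x_j)\in\omega\text{ for }1\le j\le n\Big\}.
\]
Then $T_n/n$ converges almost surely to a finite constant $\mathfrak m$, see again~\cite{CFNY}. The following is our main result.

\begin{theorem}\label{main}
There are an absolute constant $K$ and, for each $d\ge1$, a number $\alpha_0(d)>0$ with the following property. Let $\alpha\le\alpha_0(d)$ and
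\[
\chi_\alpha=\frac{K}{\log(1/\alpha)}.
\]
Then for any $c_2>0$, $p\in(0,1)$ and $\beta\in[-\infty,\infty)$, all sufficiently large $n$ and all $u\ge1$,
\[
Q\big(|\log Z_n-n\varphi|>un^{\chi_\alpha}\big)\le2e^{-u},\qquad
Q\big(|T_n-n\mathfrak m|>un^{\chi_\alpha}\big)\le2e^{-u}.
\]
\end{theorem}

In particular the variances of $\log Z_n$ and $T_n$ are $O(n^{2\chi_\alpha})$. So for $d=1$ and small $\alpha$, we have $\chi<1/3$, and there is no Tracy--Widom limit on the scale $n^{1/3}$.

The theorem has a simple heuristic explanation. If a tube of width $R$ offers an unusually large gain with probability $q$, then an equally good tube can be found at distance $Rq^{-1/d}$. The jump to it costs only $c_2R^\alpha q^{-\alpha/d}$. Since no strategy can beat the free energy, gains much larger than $R^\alpha$ must be very rare, however long the tube is. The difficulty is that the same long jumps let the polymer collect gains from many tubes. Most of the proof is devoted to showing that it cannot do so profitably.

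The next two results are much easier. They show that KPZ scaling already fails for moderate values of $\alpha$.

\begin{theorem}\label{relation}
For any $d\ge1$, $\alpha\in(0,1)$ and $\beta\in[-\infty,\infty)$, we have $\chi\le\alpha\xi$. In particular, $(\chi,\xi)\ne(1/3,2/3)$ whenever $\alpha<1/2$.
\end{theorem}

\begin{theorem}\label{wander}
Let $d\ge1$, $\alpha\in(0,1)$ and $\beta\in\R\setminus\{0\}$. There are $c,C>0$ such that for all $W\in\N$ and $n\ge CW^{d+2\alpha}$,
\[
Q\Big(\mu_n\big(\max_{j\le n}|X_j|\le W\big)>\exp\{-cnW^{-d-\alpha}\}\Big)\le\exp\{-cnW^{-d-2\alpha}\}.
\]
Consequently $\xi\ge1/(d+2\alpha)$.
\end{theorem}

For $d=1$ and $\beta\in\R\setminus\{0\}$, it follows that $\xi>2/3$ if $\alpha<1/4$, and that $\chi\le\alpha\xi<2\xi-1$ if $\alpha<1/3$.

\begin{remark}
Our proof allows $K=700$, and we make no attempt to optimize $K$ or $\alpha_0(d)$. We do not prove a lower bound on $\chi$, and we do not claim that the rate $1/\log(1/\alpha)$ is sharp. Whether $\chi<1/3$ for $d=1$ and every $\alpha<1/2$ remains open.
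\end{remark}

\subsection{Related works}
For the present model, a lower tail bound for $T_n$ was obtained in~\cite{CFNY}. Nakajima~\cite{Nak} then proved, for every $\alpha>0$, that $\log Z_n-n\varphi$ and $T_n-n\mathfrak m$ are at most of order $n^{1/2+\epsilon}$. To our knowledge this was the best bound available. For nearest neighbor polymers, Alexander and Zygouras~\cite{AZ} gained a logarithmic factor over $n^{1/2}$. Bounds of order $n^{1/2-\epsilon}$, for some $\epsilon>0$, were recently obtained for rotationally invariant first passage percolation by Basu, Sidoravicius and Sly~\cite{BSS} and by Armstrong and Bou-Rabee~\cite{AB}. The exponents $1/3$ and $2/3$ are known for solvable polymers; see Sepp\"al\"ainen~\cite{Sep}.

Departures from KPZ behavior have mostly been sought in the disorder. Heavy tails~\cite{AL,BT} and long range correlations~\cite{Lac} make the fluctuations \emph{larger}. Small fluctuations occur in planar first passage percolation along a flat edge created by percolation of the minimal weight~\cite{Zha}, which is an unrelated mechanism. Polymers with long range reference walks were studied in~\cite{Com,Wei,Bat}, with emphasis on the phase transition and on localization.

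Several of our ideas have antecedents. Choosing the best of many independent copies, as in Lemma~\ref{best}, is in the spirit of Dekking and Host~\cite{DH}. The fractional moment argument in Section~\ref{s2} follows Comets and Vargas~\cite{CV}. Theorem~\ref{relation} adapts the usual argument for $\chi\le2\xi-1$, see~\cite{Cha13}, with a H\"older bound in place of curvature. Theorem~\ref{wander} is a form of the inequality $\chi\ge(1-d\xi)/2$ of Newman and Piza~\cite{NP}, and its proof uses the coupling method of Chatterjee~\cite{Cha19}. The main new ingredient is the renormalization in Section~\ref{s3}.

\subsection{Organization of the paper}
In Section~\ref{s2} we state a multi-scale estimate and deduce Theorem~\ref{main} from it. The estimate is proved in Section~\ref{s3}. Section~\ref{s4} contains the proofs of Theorems~\ref{relation} and~\ref{wander}.

\section{Proof of Theorem~\ref{main}}\label{s2}

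Let $h(r)=c_2r^\alpha$, and let $B(x,R)$ be the closed $l^1$-ball. A path from $(s,x)$ to time $t$ is a sequence $\pi=(x_s,\dots,x_t)$ with $x_s=x$. It has one step $(x_{j-1},x_j)$ for each time $j\in(s,t]$, and its weight is
\[
w(\pi)=\prod_{j=s+1}^tf(|x_j-x_{j-1}|)\,e^{\beta\eta(j,x_j)-\varphi}.
\]
The weight of a set of paths is the sum of their weights. The paths from $(0,0)$ to time $n$ have weight $\bar Z_n=e^{-n\varphi}Z_n$.

To treat $T_n$ at the same time, take $c_2=1$, let paths live in $\R^d$, and give the step at time $j$ the weight $e^{\mathfrak m-h(|x_j-x_{j-1}|)}1_{\{(j,x_j)\in\omega\}}$. Replace every sum over paths by a supremum, so that $\bar Z_n=e^{n\mathfrak m-T_n}$. In both cases, besides independence and invariance under integer shifts, we use only the following facts.
\begin{itemize}
\item[(P1)] Weights are multiplicative under concatenation, and $n^{-1}\log\bar Z_n\to0$ almost surely.
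\item[(P2)] There is a deterministic $\kappa\ge1$ such that, for all $r\ge0$, the single steps of length at least $r$ from any given point have weight at most $e^{\kappa}(1+r)^de^{-h(r)}$.
\item[(P3)] Moving the starting point of a path from $x$ to $x'$ multiplies its weight by at least $e^{-h(|x-x'|)}$.
\end{itemize}
Property (P2) is an elementary tail estimate, and (P3) follows from the subadditivity of $h$.

Fix $\ell,R\in\N$ and $g>0$. Let $\In(s,x;t)$ be the set of paths from $(s,x)$ to time $t$ which stay in $B(x,R)$. Let $\Out(s,x;t)$ be the set of those which leave $B(x,R)$ for the first time at $t$. We call $(s,x,t)$ an \emph{$(\ell,R,g)$-defect}, based at $x$ and with time interval $(s,t]$, if $0<t-s\le\ell$ and
\[
w(\In(s,x;t))>e^{g}\qquad\text{or}\qquad w(\Out(s,x;t))>e^{-4g}.
\]
This event depends only on the environment at times in $(s,t]$. Let $\nu(\pi)$ be the smallest number of steps whose deletion splits $\pi$ into pieces of diameter at most $2R$.

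\begin{lemma}\label{defects}
Assume $g\ge\kappa+\log(8\ell)$. Fix a spatial region $U$ and an interval $(s,t]$ with $t-s\le j\ell$, $j\in\N$. Let $\cN$ be the largest number of defects based in $U$ whose time intervals are disjoint subsets of $(s,t]$. Then $Q(\cN\ge i)\le Q(\cN\ge1)^i$, and for every $x\in U$,
\[
\sum_{\pi}w(\pi)e^{g\nu(\pi)}\le e^{(5\cN+3)jg},
\]
where the sum runs over the paths in $U$ from $(s,x)$ to time $t$.
\end{lemma}

\begin{proof}
Suppose first that $\cN=0$. Cut $\pi$ successively into segments. A segment ends when it first leaves the ball of radius $R$ around its starting point (an exit segment), or else after $\ell$ steps or at time $t$ (an inner segment). There are at most $j$ inner segments. Deleting the last step of each segment shows that $\nu(\pi)$ is at most the number of segments. Give each segment an extra factor $e^g$. Then an inner segment contributes at most $e^{2g}$, and a possibly empty run of exit segments contributes at most $\sum_{i\ge0}(\ell e^{-3g})^i\le2$. The sum is therefore at most $\sum_{i=0}^j2(2e^{2g})^i\le e^{3jg}$.

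In general, put $\sigma_0=s$ and let $\sigma_i$ be the earliest end time of a defect based in $U$ with time interval in $(\sigma_{i-1},t]$. These are stopping times, and exactly $\cN$ of $\sigma_1,\sigma_2,\dots$ exist. This gives the first claim. Removing the steps at these times leaves at most $\cN+1$ intervals without defects, and each removed step contributes at most $e^{\kappa+g}\le e^{2g}$.
\end{proof}

We now fix the parameters
\[
L=\lceil\alpha^{-1/2}\rceil,\qquad M=\lceil10^{6/\alpha}\rceil,\qquad A=M^\alpha\in[10^6,2\cdot10^6].
\]
We say that the triple $(\ell,R,g)$ is \emph{good} if
\[
Q\big(\text{there is a defect $(s,x,t)$ with }0\le s<\ell,\ x\in[0,R)^d\big)\le M^{-6d}.
\]
Here is the key estimate.

\begin{proposition}\label{key}
There is $\alpha_0(d)>0$ such that for $\alpha\le\alpha_0(d)$, one can find $R_0\in\N$, depending on the parameters of the model, for which
\[
(\ell_k,R_k,g_k)=\big(L^k,\ M^kR_0,\ h(R_k)/20\big)
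\]
is good for every $k\ge0$.
\end{proposition}

The point is that $g_k$ grows by the bounded factor $A$ while time grows by the large factor $L$. Thus $g_k=g_0\ell_k^{\chi_0}$, where $\chi_0=\log A/\log L\le30/\log(1/\alpha)$.

\begin{proof}[Proof of Theorem~\ref{main} assuming Proposition~\ref{key}]
In this proof $c,C>0$ do not depend on $n$ or $u$, and $n$ is large. Let $(\ell,R,g)=(\ell_k,R_k,g_k)$ for the smallest $k$ with $\ell_k\ge n^{20}$. Then $g$ is of order $n^{20\chi_0}$. Put $\theta=(\log n)/g$, so that $e^{\theta g}=n$, $\theta<1$ and $e^{\theta\kappa}\le2$. Let $\Delta_z=Rz+[0,R)^d$ for $z\in\Z^d$ and $U=B(0,(d+1)R)$. Let $\cN$ be as in Lemma~\ref{defects} for $U$ and $(0,n]$.

The interval $(0,\ell]$ contains $\lfloor\ell/n\rfloor$ disjoint intervals of length $n$, which carry independent environments. By goodness, a given one of them contains a defect based in $\Delta_0$ with probability at most $2n/\ell$. Hence $Q(\cN\ge1)\le Cn^{-19}$. Define
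\[
Y_t=\sup_{x\in\Delta_0}w(\In(0,x;t)),\qquad Y=\max_{0\le t\le n}Y_t\ge1 .
\]
We have $Y\le e^g$ if $\cN=0$. Otherwise $Y\le e^{8\cN g}$ by Lemma~\ref{defects}. Therefore
\begin{equation}\label{Ymom}
Q[Y^{2\theta};\cN\ge1]\le\sum_{i\ge1}(Cn^{-19}n^{16})^i\le Cn^{-3},\qquad Q[Y^{2\theta}]\le2n^2 .
\end{equation}

Next, for $1\le t\le n$ and $z\in\Z^d$, let
\[
O(t,z)=\sup_{x\in\Delta_0}w\big(\{\pi\in\Out(0,x;t):x_t\in\Delta_z\}\big).
\]
This is at most $e^{-4g}$ if $\cN=0$, and is always at most $e^\kappa Y$. So $Q[O(t,z)^\theta]\le Cn^{-3}$ by \eqref{Ymom}. When $|z|\ge2(d+1)$, the last step has length at least $r=R|z|/2$, and $h(r)\ge10g|z|^\alpha$. Since $\kappa+d\log(1+r)\le h(r)/2$ for large $n$, (P2) gives $O(t,z)\le Ye^{-5g|z|^\alpha}$. Thus $Q[O(t,z)^\theta]\le2n^{1-5|z|^\alpha}$ for such $z$, and
\[
S:=\sum_{t=1}^n\sum_{z\in\Z^d}Q[O(t,z)^\theta]\le Cn^{-2}\le\frac14 .
\]

\emph{Upper tail.} Cut a path of length $n$ into exit segments followed by one inner segment, which may be empty. Fix the end time of each exit segment and the cell $\Delta_z$ in which it ends. The weight of the corresponding paths is at most a product of independent shifted copies of the variables $O(t,z)$ and $Y$. Using $(\sum a_i)^\theta\le\sum a_i^\theta$, we get
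\[
Q[\bar Z_n^\theta]\le Q[Y^\theta]\sum_{i\ge0}S^i\le4n.
\]
Hence for $u\ge1$,
\begin{equation}\label{up}
Q(\log\bar Z_n>2ug)\le4n^{1-2u}\le e^{-u}.
\end{equation}

\emph{Lower tail.} Cut a path of length $jn$ in the same way, but now end a segment also when it has made $n$ steps without exiting. Such a segment can end in at most $3^d$ cells. There are at least $j$ complete segments, so
\[
Q[\bar Z_{jn}^\theta]\le Q[Y^\theta]\sum_{i\ge j}\big(S+3^dQ[Y_n^\theta]\big)^i .
\]
If $3^dQ[Y_n^\theta]\le1/4$, this decays exponentially as $j\to\infty$, contradicting (P1). So $Q[Y_n^\theta]>3^{-d}/4$. The Paley--Zygmund inequality and \eqref{Ymom} then give
\[
Q(Y_n\ge e^{-g})=Q(Y_n^\theta\ge1/n)\ge cn^{-2}.
\]
The variable $Y_n$ depends only on the environment in $U$. For $r=Rn^3u^{1/\alpha}$, the ball $B(0,r)$ contains at least $cn^3u$ disjoint integer translates of $U$. If the copy of $Y_n$ in one of them is at least $e^{-g}$, then $\log\bar Z_n\ge-g-h(r)$ by (P3). Since $h(r)=20ugn^{3\alpha}$,
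\begin{equation}\label{low}
Q\big(\log\bar Z_n<-21ugn^{3\alpha}\big)\le\exp\{-cnu\}\le e^{-u}.
\end{equation}
Finally $20\chi_0+3\alpha<700/\log(1/\alpha)$, so the theorem follows from \eqref{up} and \eqref{low}.
\end{proof}

\section{Proof of Proposition~\ref{key}}\label{s3}

In this section $C$ denotes constants depending only on $d$, and $\alpha$ is taken small depending only on $d$. We write
\[
\lambda=\log(1/\alpha),\qquad N=d/\alpha,\qquad q=9L .
\]
For a region $D$ and $I=(s,t]$, define the \emph{gain}
\[
G_D(I)=\log\sup_{x\in D}w\big(\{\text{paths in $D$ from $(s,x)$ to time $t$}\}\big).
\]
It is increasing in $D$, subadditive over adjacent intervals, and zero for empty $I$.

Call $(\ell,R,g)$ \emph{admissible} if $h(R)\ge20g$ and
\begin{equation}\label{adm}
b:=\kappa+\log(L^2\ell)+d\log(M^2R)\le g/L .
\end{equation}
The induction consists of the following two steps. The first enlarges space only. The second is the essential one.

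\begin{lemma}\label{space}
If $(\ell,R,g)$ is admissible and good, then $(\ell,MR,8g)$ is good.
\end{lemma}

\begin{lemma}\label{time}
Let $(\ell,R,g)$ and $(\tau,R,g_*)$ be admissible and good. Suppose that $h(R)=20g$, that $g_*\le g/L$, and that $\ell/\tau$ is an integer not larger than $e^{\lambda^2}$. Then $(L\ell,MR,Ag)$ is good.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $m=\lceil\lambda\rceil$, so that $L^m\le e^{\lambda^2}$ and $(A/8)^m\ge L$. Since $g_k=A^kc_2R_0^\alpha/20$, we can choose $R_0$ so large that $\kappa\ell_m\le g_0$ and
\begin{equation}\label{R0}
\kappa+\log\ell_{k+m+2}+d\log R_{k+m+2}\le g_k/L\qquad\text{for all }k\ge0 .
\end{equation}

For $k\le m$ there are no defects at all. Indeed $w(\In)\le e^{\kappa\ell_k}\le e^{g_k}$. Moreover, a path in $\Out$ has a step of length at least $r=R_k/\ell_k$, and $h(r)\ge10g_k$ because $\ell_k^\alpha\le e^{\alpha\lambda^2}\le2$. By (P2),
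\[
w(\Out)\le\ell_ke^{\kappa\ell_k}(1+r)^de^{-10g_k}\le e^{-4g_k}.
\]

Now suppose that the claim holds up to some $k\ge m$. By \eqref{R0}, the triple $(\ell_k,R_k,g_k)$ and the triples $(\ell_{k-m},R_{k-m+i},8^ig_{k-m})$, $0\le i\le m$, are admissible. Applying Lemma~\ref{space} $m$ times shows that $(\ell_{k-m},R_k,8^mg_{k-m})$ is good. Since $8^mg_{k-m}\le g_k/L$, Lemma~\ref{time} gives the claim for $k+1$.
\end{proof}

\subsection{Enlarging space}
Let $(\ell,R,g)$ be admissible and good. Let $U=B(0,(d+1)MR)$, and let $T$ be a multiple of $\ell$ with $T/\ell\le2Le^{\lambda^2}$. Then $[0,T)\times U$ is covered by at most $M^{2d}$ integer translates of $[0,\ell)\times[0,R)^d$. In the notation of Lemma~\ref{defects} for $(0,T]$, we thus have $Q(\cN\ge1)\le M^{-4d}$ and $Q(\cN\ge2)\le M^{-8d}$. So outside an event of probability $M^{-8d}$,
\begin{equation}\label{event}
\sum_\pi w(\pi)e^{g\nu(\pi)}\le e^{8jg}
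\end{equation}
for all $j\in\N$, $x\in U$ and $(s,t]\subset(0,T]$ with $t-s\le j\ell$. The sum is again over the paths in $U$ from $(s,x)$ to time $t$.

Call a path \emph{tame} if $\nu(\pi)\le q$, and \emph{wild} otherwise. Call a step \emph{long} if its length exceeds $2R$. We record two facts.
\begin{itemize}
\item[(a)] Under \eqref{event}, the wild paths in $U$ from $(s,x)$ to time $t$ have weight at most $e^{8Lg-qg}=e^{-Lg}$, provided that $t-s\le L\ell$.
\item[(b)] A tame path has at most $q$ long steps. If $r\ge2R$ and all steps of one of its subpaths have length at most $r$, then this subpath has diameter at most $2R(q+1)+qr\le3qr$.
\end{itemize}
The next lemma shows that only gains need to be controlled.

\begin{lemma}\label{exit}
Let $j\in\{1,L\}$, $T=2j\ell$ and $g\le g'\le Ag$. Suppose that \eqref{event} holds, and that $G_U(I)\le g'$ for all intervals $I\subset(0,T]$ of length at most $j\ell$. Then there is no $(j\ell,MR,g')$-defect $(s,x,t)$ with $0\le s<j\ell$ and $x\in[0,MR)^d$.
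\end{lemma}

\begin{proof}
Since $B(x,MR)\subset U$, the bound on $w(\In)$ is immediate. Let $\pi$ leave $B(x,MR)$ for the first time at $t$, and let $\pi^-$ be $\pi$ without its last step. By (a), the paths with $\pi^-$ wild have weight at most $e^{\kappa-Lg}\le e^{-5g'}$, as $L\ge6A$ for small $\alpha$.

If $\pi^-$ is tame, then $\pi$ has a step longer than $r=MR/(4q)$. Otherwise (b) would bound its diameter by $4qr=MR$. We have $h(r)=(4q)^{-\alpha}Ah(R)\ge10g'$. Splitting the path at this step and before its last step, we bound the weight of these paths by
\[
j\ell\cdot e^{2g'+\kappa}\cdot e^\kappa(1+r)^de^{-10g'}\le e^{2b-8g'}\le e^{-5g'} .
\]
Hence $w(\Out)\le2e^{-5g'}\le e^{-4g'}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{space}]
Take $T=2\ell$. Under \eqref{event} we have $G_U(I)\le8g$ for intervals of length at most $\ell$, so Lemma~\ref{exit} applies with $j=1$ and $g'=8g$.
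\end{proof}

\subsection{Enlarging time}
We need two more lemmas. The first makes precise the heuristics given after Theorem~\ref{main}. It is important that the bound does not depend on the time interval.

\begin{lemma}\label{best}
There is $C_1=C_1(d)\ge1$ such that for all $R\in\N$, $x\in\Z^d$, $y>0$ and all time intervals $I$,
\[
Q\big(G_{B(x,R)}(I)\ge y\big)\le\big(h(C_1R)/y\big)^{N}.
\]
\end{lemma}

\begin{proof}
Let $\rho$ be this probability and $t$ the length of $I$. We may assume $\rho>0$. The balls $B_z=B(3Rz,R)$, $z\in\Z^d$, are disjoint. Put $z_0=0$, and let $z_i$ be a point closest to $z_{i-1}$ such that $G_{B_{z_i}}(((i-1)t,it])\ge y$. The distances $|z_i-z_{i-1}|$ are independent and identically distributed, and
\[
Q(|z_1|>v)\le(1-\rho)^{v^d/C}\quad\text{for }v\ge1.
\]
So $r_i=3R|z_i-z_{i-1}|+2R$ has mean at most $C_1R\rho^{-1/d}$.

Keep only the paths which are in $B_{z_i}$ at all times in $((i-1)t,it]$, for each $i$. By (P3), $\log\bar Z_{nt}\ge\sum_{i=1}^n(y-h(r_i))$. Now (P1), the law of large numbers and the concavity of $h$ give
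\[
y\le Q[h(r_1)]\le h(C_1R)\rho^{-\alpha/d}.\qedhere
\]
\end{proof}

The second lemma is deterministic. It selects, among the tubes visited by a path, those whose gains are too unlikely to be explained by the lengths of the jumps between them.

\begin{lemma}\label{concave}
Let $\Phi:(0,\infty)\to\R$ be increasing and concave. Let $\gamma_1,\dots,\gamma_v\in\R$ and $h_1,\dots,h_{v-1}>0$ satisfy $\Gamma:=\sum_i\gamma_i-\sum_ih_i>0$. Then there are indices $i_1<\dots<i_k$, $k\ge1$, such that all $\gamma_{i_l}$ are positive and
\[
\sum_{l=1}^k\Phi(\gamma_{i_l})-\sum_{l=1}^{k-1}\Phi\Big(\max_{i_l\le i<i_{l+1}}h_i\Big)\ge\Phi(\Gamma).
\]
\end{lemma}

\begin{proof}
We use induction on $v$, the case $v=1$ being trivial. Split the sequence at a largest $h_i$, say $h_*$, and write $\Gamma=\Gamma'+\Gamma''-h_*$, where $\Gamma'$ and $\Gamma''$ are the totals of the two parts. If $\Gamma'\le h_*$, then $\Gamma''\ge\Gamma$ and we use the indices obtained for the second part. The case $\Gamma''\le h_*$ is symmetric.

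Otherwise we take the union of the indices obtained for the two parts. The maximum between them is $h_*$, and concavity gives $\Phi(\Gamma')+\Phi(\Gamma'')-\Phi(h_*)\ge\Phi(\Gamma'+\Gamma''-h_*)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{time}]
Let $T=2L\ell$ and $\delta=8g/L$. Let $\mathcal E$ be the event that \eqref{event} holds for both triples in the statement, so that $Q(\mathcal E^c)\le2M^{-8d}$. The symbols $\nu$ and $b$ refer to $(\ell,R,g)$. On $\mathcal E$, the second triple gives
\begin{equation}\label{short}
G_U(I)\le\delta\quad\text{for all intervals }I\subset(0,T]\text{ of length at most }\tau .
\end{equation}
Divide $(0,T]$ into $J=T/\tau\le e^{2\lambda^2}$ \emph{blocks} of length $\tau$. A \emph{grid interval} is a nonempty union of consecutive blocks.

\smallskip
\emph{Step 1: the gain in one tube.}
Let $W=6qR$ and $\cZ=\{\lfloor x/W\rfloor:x\in U\}$, with integer parts taken coordinatewise. Then $\#\cZ\le M^d$. For $z\in\cZ$, put $D_z=U\cap B(Wz,(d+1)W)$. Let
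\[
a=h\big(C_1(d+1)W\big).
\]
Since $q^\alpha\to1$ as $\alpha\to0$, we have $20g\le a\le21g$. By Lemma~\ref{best},
\begin{equation}\label{power}
Q(G_{D_z}(I)\ge y)\le(a/y)^N .
\end{equation}
For a grid interval $I$, define $\hat G(I,z)=G_{D_z}(I)$ if $G_{D_z}\le\delta$ on each block in $I$, and $\hat G(I,z)=-\infty$ otherwise. This variable depends only on the environment during $I$, and it equals $G_{D_z}(I)$ on $\mathcal E$.

We upgrade \eqref{power} to an exponential tail. Suppose that $\hat G(I,z)\ge21ai$ with $i\in\N$. Starting from the left end of $I$, successively cut off the shortest grid interval whose gain is at least $e^3a$. By subadditivity, each of these intervals has gain less than $e^3a+\delta\le21a$, and what is left at the end has gain less than $e^3a$. So at least $i$ intervals are cut off. There are at most $J^i$ possibilities for the first $i$ of them. By \eqref{power} and independence,
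\begin{equation}\label{expo}
Q(\hat G(I,z)\ge21ai)\le(Je^{-3N})^i\le e^{-2Ni}.
\end{equation}

Define the increasing concave function
\[
\Phi(y)=\begin{cases}\log(y/a),&0<y\le100a,\\ \log100-1+y/(100a),&y>100a.\end{cases}
\]
It satisfies $\log(y/a)\le\Phi(y)\le y/a$. For $y\ge100a$, we also have
\[
\frac{y}{100a}\le\Phi(y)\le2\Big(\frac{y}{21a}-1\Big).
\]
Thus \eqref{power} and \eqref{expo} give $Q(\hat G(I,z)\ge y)\le e^{-N\Phi(y)}$ for all $y>0$.

Let $V(I,z)=\exp\{N\Phi(\hat G(I,z))\}$ if $\hat G(I,z)>0$, and $V(I,z)=0$ otherwise. Then $Q(V(I,z)\ge u)\le1/u$ for all $u>0$. Moreover $V(I,z)\le e^{NJ}$, because $\hat G(I,z)\le J\delta\le Ja$. Therefore
\begin{equation}\label{EV}
Q[V(I,z)]\le1+NJ .
\end{equation}

\smallskip
\emph{Step 2: skeletons.}
Fix $x\in U$ and $(s,t]\subset(0,T]$ with $t-s\le L\ell$. Consider a tame path in $U$ from $(s,x)$ to time $t$. Call a block \emph{clean} if it is contained in $(s,t]$ and the path makes no long step in it. Let $I_1<\dots<I_v$ be the maximal runs of consecutive clean blocks. By (b), we have $0\le v\le q+1$.

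Put $z_i=\lfloor y_i/W\rfloor$, where $y_i$ is the position of the path at the left endpoint of $I_i$. By (b), the path has diameter at most $W$ during $I_i$, so it stays in $D_{z_i}$. Between $I_i$ and $I_{i+1}$ there is a long step. Let $t_i$ be the time of the longest step there (the first one in case of a tie), and let $r_i\ge2R$ be the integer part of its length. We call
\[
\big((I_i,z_i)_{i\le v},\ (t_i,r_i)_{i<v}\big)
\]
the \emph{skeleton} of the path. For each $i$ there are at most $T^3M^d\cdot M^2R\le e^{3b}$ choices. So by \eqref{adm} the number of skeletons is at most $e^{4b(q+1)}\le e^{40g}$.

The part of $(s,t]$ outside the $I_i$ is covered by $q+2$ blocks. After removing the times $t_i$, it consists of at most $2q+2$ intervals of length at most $\tau$. By \eqref{short} and (P2), on $\mathcal E$ the paths with a given skeleton have weight at most
\begin{equation}\label{skel}
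\exp\{\Gamma+qb+(2q+2)\delta\}\le\exp\{\Gamma+169g\},
\end{equation}
where
\[
\Gamma=\sum_{i=1}^v\hat G(I_i,z_i)-\sum_{i=1}^{v-1}h(r_i).
\]

We also need a geometric constraint. For $i<j$, let $r_{ij}=\max(r_i,\dots,r_{j-1})$. All steps between $y_i$ and $y_j$ have length at most $2r_{ij}$, so $|y_i-y_j|\le6qr_{ij}$ by (b). Since $W\le3qr_{ij}$, it follows that $W(1+|z_i-z_j|)\le Cqr_{ij}$. Hence, for a suitable $C_2=C_2(d)$,
\begin{equation}\label{kernel}
\begin{split}
e^{-N\Phi(h(r_{ij}))}&\le\Big(\frac{a}{h(r_{ij})}\Big)^N=\Big(\frac{C_1(d+1)W}{r_{ij}}\Big)^d\\
&\le\Big(\frac{C_2q}{1+|z_j-z_i|}\Big)^d=:\psi(z_j-z_i).
\end{split}
\end{equation}
The exponent $d$ here is borderline summable: $\sum_{z'\in\cZ}\psi(z'-z)\le Cq^d\log M$ for $z\in\cZ$. This expresses that the cost of a jump balances the number of tubes it can reach.

\smallskip
\emph{Step 3: a bound for all skeletons at once.}
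Define
\[
\Xi=\sum_{k=1}^{q+1}\ \sum_{I_1<\dots<I_k}\ \sum_{z_1,\dots,z_k\in\cZ}\ \prod_{l=1}^kV(I_l,z_l)\prod_{l=1}^{k-1}\psi(z_{l+1}-z_l),
\]
where the $I_l$ now run over all disjoint grid intervals in increasing order. The factors $V(I_l,z_l)$ in each term are independent. By \eqref{EV},
\[
Q[\Xi]\le M^d\sum_{k=1}^{q+1}\big(J^2(1+NJ)\,Cq^d\log M\big)^k\le M^de^{Cq\lambda^2}\le M^{2d}.
\]
In the last inequality we used that $q\lambda^2=o(1/\alpha)$, whereas $\log M\ge1/\alpha$. Hence $Q(\Xi>M^{10d})\le M^{-8d}$.

Suppose that $\mathcal E$ occurs and $\Xi\le M^{10d}$. Take the skeleton of any path as in Step~2, and suppose that $\Gamma>0$. Apply Lemma~\ref{concave} with $\gamma_i=\hat G(I_i,z_i)$ and $h_i=h(r_i)$. Together with \eqref{kernel}, it bounds $e^{N\Phi(\Gamma)}$ by a single term of $\Xi$. Since $M^d=A^N$, we obtain $\Phi(\Gamma)\le10\log A\le146$. Therefore
\[
\Gamma\le14600\,a\le4\cdot10^5g .
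\]
Summing \eqref{skel} over the skeletons, and using (a) for the wild paths, we conclude that
\[
e^{G_U((s,t])}\le\exp\{(4\cdot10^5+209)g\}+e^{-Lg}\le e^{Ag}
\]
for all $(s,t]\subset(0,T]$ with $t-s\le L\ell$. Lemma~\ref{exit} now applies with $j=L$ and $g'=Ag$. The exceptional events have total probability at most $3M^{-8d}\le M^{-6d}$, which completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{relation} and~\ref{wander}}\label{s4}

\begin{proof}[Proof of Theorem~\ref{relation}]
Let $\zeta>\xi$, $W=\lceil n^\zeta\rceil$ and $y=(3W,0,\dots,0)$. Let $\bar Z_n(x)$ be the weight of all paths from $(0,x)$ to time $n$, and let $e^{F(x)}$ be the weight of those which stay in $B(x,W)$. By (P3),
\[
|\log\bar Z_n(0)-\log\bar Z_n(y)|\le h(3W).
\]
By the definition of $\xi$, with probability tending to one we have $0\le\log\bar Z_n(x)-F(x)\le1$ for both $x\in\{0,y\}$. In that case $|F(0)-F(y)|\le h(3W)+1$.

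Since $F(0)$ and $F(y)$ are independent, Fubini's theorem provides real numbers $m_n$ such that $Q(|F(0)-m_n|\le h(3W)+1)\to1$. Hence $|\log\bar Z_n-m_n|\le h(3W)+2$ with probability tending to one, and $\chi\le\alpha\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wander}]
Replacing $\eta$ by $1-\eta$ if necessary, we may assume $\beta>0$. Let $D=B(0,W)$ and $t=\lceil C_0W^{d+2\alpha}\rceil$, with $C_0$ to be chosen. Let $e^{F(\eta)}$ be the weight of the paths in $D$ from $(0,0)$ to time $t$, and let $\mu^D$ be the corresponding polymer measure. We first show that $F$ is not concentrated on the scale $W^\alpha$.

Let $\eta'$ be obtained from $\eta$ by turning each one into a zero independently with probability $\epsilon=c_0(t\,\#D)^{-1/2}$, where $c_0\le1/2$. Put $\Delta=F(\eta)-F(\eta')\ge0$. Turning a single one at $(j,x)$ into a zero decreases $F$ by at least $(1-e^{-\beta})\mu^D(X_j=x)$. Differentiate in the Bernoulli parameter $p'$, keeping the normalization $\varphi$ fixed. Russo's formula gives
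\[
\frac{{\rm d}}{{\rm d}p'}Q_{p'}[F]\ge\frac{1-e^{-\beta}}{p'}\,Q_{p'}\big[\mu^D[H_t^\eta]\big]\ge(1-e^{-\beta})t .
\]
The last inequality holds because $\mu^D[H_t^\eta]$ is non-decreasing in $\beta$ and has mean $p't$ at $\beta=0$. Thus $Q[\Delta]\ge2c_3\epsilon t$ with $c_3=p(1-e^{-\beta})/2$.

On the other hand, $\Delta\le\beta\mu^D[H_t^\eta-H_t^{\eta'}]$ by Jensen's inequality. So $Q[\Delta^2]\le2\beta^2(\epsilon t)^2$ as soon as $\epsilon t\ge1$. The Paley--Zygmund inequality yields
\[
Q(\Delta\ge c_3\epsilon t)\ge c_4,
\]
where $c_4>0$ depends only on $p$ and $\beta$.

By Pinsker's inequality, the laws of $\eta$ and $\eta'$ on $(0,t]\times D$ are within total variation distance $C(p)c_0$. Fix $c_0$ so that this is at most $c_4/2$. For an interval $I$ shorter than $c_3\epsilon t$, we have
\[
Q(F(\eta)\in I)+Q(F(\eta')\in I)\le2-c_4,
\]
and hence $Q(F\in I)\le1-c_4/4$. So an independent copy $F'$ of $F$ satisfies
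\begin{equation}\label{anti}
Q(F'-F>c_3\epsilon t/3)\ge c_4/8 .
\end{equation}
Since $\epsilon t\ge c(d)c_0\sqrt{C_0}\,W^\alpha$, we can fix $C_0$ so large that $\epsilon t\ge1$ and $c_3c_4\epsilon t/48\ge5h(4W)$.

Now cut $(0,n]$ into $k=\lfloor n/t\rfloor\ge1$ intervals of length $t$ and one shorter interval, possibly empty. Let $F_i$ and $F_i'$ be the analogues of $F$ on the $i$-th interval for $D$ and for the disjoint ball $D+(3W,0,\dots,0)$, with paths starting from the centers. By (P3), the paths which stay in $D$ up to time $n$ have weight at most $\exp\sum_i(F_i+h(W))$. By choosing the better ball in each interval, we also get
\[
\bar Z_n\ge\exp\sum_i\big(\max(F_i,F_i')-h(4W)\big).
\]
Therefore
\[
\log\mu_n\big(\max_{j\le n}|X_j|\le W\big)\le4kh(4W)-\sum_{i=1}^k(F_i'-F_i)_+ .
\]
By \eqref{anti} and Hoeffding's inequality, with probability at least $1-e^{-ck}$ there are at least $c_4k/16$ indices $i\le k$ with $F_i'-F_i>c_3\epsilon t/3$. The right-hand side is then at most $-kh(4W)$. Since $k\ge n/(2t)$, the theorem follows.
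\end{proof}

\end{document}
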